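\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ip}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Unstable algebraic spirals]{Instability and non-uniqueness of self-similar algebraic spirals for the 2-D incompressible Euler equations}
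\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that self-similar algebraic spirals of the unforced 2-D Euler equations can be unstable arbitrarily close to the power-law vortex, and that the instability destroys uniqueness. For every $\mu\ge200$ we find positive real-analytic profiles $g$, as close to a constant as we please, such that the spiral with initial vorticity $|x|^{-1/\mu}g(\theta)$ has an unstable eigenvalue in self-similar variables. This datum has a one-parameter family of weak solutions, all with vorticity comparable to $|x|^{-1/\mu}$. The instability comes from chains of echoes in the core, which are closed into loops by the slight ellipticity of the streamlines.
\end{abstract}
\maketitle

\section{Introduction}

We consider the Cauchy problem for the 2-D incompressible Euler equations without external force,
\begin{equation}\label{euler}
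v_t+v\cdot\nabla v+\nabla P=0,\qquad \operatorname{div}v=0,\qquad x\in\RR^2.
\end{equation}
In terms of the vorticity $\omega$ and the stream function $\Psi$, they read
\begin{equation}\label{vort}
\omega_t+v\cdot\nabla\omega=0,\qquad v=\nabla^\perp\Psi,\qquad \Delta\Psi=\omega .
\end{equation}

Solutions with bounded and integrable vorticity are unique by Yudovich's theorem \cite{Yu}. Self-similar solutions $\omega=t^{-1}\Omega(x/t^\mu)$ have long been the main candidates for non-uniqueness beyond this class. They arise from homogeneous data
\begin{equation}\label{data}
\omega|_{t=0}=|x|^{-\frac1\mu}g(\theta),\qquad \theta\in\TT=\RR/2\pi\mathbb Z.
\end{equation}
Jia and \v Sver\'ak \cite{JS} explained, for the Navier--Stokes equations, how an unstable eigenvalue of a self-similar profile leads to further solutions with the same datum. Vishik \cite{Vis} carried out such a scheme for the Euler equations with a force. For the unforced equations, numerical evidence of non-uniqueness from data \eqref{data} is given in \cite{BM,BS}.

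A constant $g$ gives the stationary \emph{power-law vortex}, which was proposed in \cite{Book} as a background that needs no force. Binz and Coiculescu \cite{BC1,BC2} showed that it is linearly stable, and that it is the only renormalized solution with its datum in a natural class. Unforced non-uniqueness with $L^1\cap L^p$ vorticity was recently obtained in another way, by Choi \cite{Ch3}, Coiculescu \cite{Co} and Hou, Qin, Song and Zhang \cite{H2}. Their data consist of infinitely many unstable configurations on separated scales. A construction from a discretely self-similar background is announced in \cite{BC2}, and linear ill-posedness around some non-radial homogeneous steady states is proved in \cite{Co0}.

When $g$ is close to a constant, the rays from the origin roll up into algebraic spirals. Such solutions were first constructed by Elling \cite{E1,E2}. Shao, Wei and Zhang proved the following extension.

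\begin{thm}[\cite{SWZ}]\label{thm:SWZ}
For $\mu>\frac12$ there is $\e>0$ with the following property. If $g\in L^1(\TT)$ is $\frac{2\pi}m$-periodic, $m\ge2$, and its mean $\bar g$ satisfies $\|g-\bar g\|_{L^1}\le\e m^{1/2}|\bar g|$, then \eqref{euler}, \eqref{data} has a self-similar weak solution.
\end{thm}

Choi \cite{Ch1} constructed spirals without symmetry for $\mu>1$. Weak self-similar solutions for large data are constructed in \cite{Ch2,H1}. The remarks following the main theorem of \cite{SWZ} raise three questions about algebraic spirals:
\begin{itemize}
\item[1.] Are they stable?
\item[2.] Are they unique in a class broader than the one in which they are constructed?
\item[3.] Does their stability bear on non-uniqueness for unbounded vorticity?
\end{itemize}
Our aim is to show that, when no symmetry is imposed, stability and uniqueness both fail in every neighborhood of the power-law vortex, and that the first failure causes the second.

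\begin{defn}
A \emph{weak solution} of \eqref{euler} on $[0,1]$ is a divergence-free field $v\in C(\RR^2\times[0,1])$ such that
\[
\int v\cdot w\,dx\Big|_{t=0}+\int_0^1\!\!\int v\cdot w_t+(v\otimes v):\nabla w\,dx\,dt=0
\]
for all divergence-free $w\in C_c^\infty(\RR^2\times[0,1))$.
\end{defn}

Throughout, $\al=1/\mu$ and $\gamma=2-\al$. Here is our main result.

\begin{thm}\label{main}
Let $\mu\ge200$, $0<\delta<1$ and $N\ge10$. There is a real-analytic $g:\TT\to\RR$, with $|g-\gamma|<\delta$ on $\{|\Im\theta|<\frac12\}$, for which \eqref{euler}, \eqref{data} has a family $v_c$, $c\in(-c_0,c_0)$, of pairwise distinct weak solutions on $[0,1]$ with the same initial velocity. They have the following properties.
\begin{enumerate}[(i)]
\item $v_0$ is a self-similar algebraic spiral.
\item The vorticity $\omega_c$ is continuous for $x\neq0$, $0\le t\le1$, and
\[
\big||x|^{\al}\omega_c-\gamma\big|<\delta,\qquad |v_c|\le C|x|^{1-\al}.
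\]
In particular, $\omega_c\in C([0,1];L^p_{\rm loc})$ for all $p<2\mu$.
\item The linearization of \eqref{vort} at $v_0$ has a nonzero solution with stream function $t^{2\mu-1+\Lambda}\psi(x/t^\mu)$, where $\Re\Lambda\ge N$ and $|\psi(x)|\le C|x|^\gamma$. Moreover,
\begin{equation}\label{expansion}
\Psi_c=\Psi_0+c\,\Re\big[t^{2\mu-1+\Lambda}\psi(x/t^\mu)\big]+O\big(t^{2\Re\Lambda}|x|^\gamma\big).
\end{equation}
\end{enumerate}
\end{thm}

Some comments on this result are in order.
\begin{enumerate}[1.]
\item The theorem carries out the scheme of Jia--\v Sver\'ak and Vishik for the unforced Euler equations with homogeneous data. The datum is positive, has a single singular point, and decreases along every ray. Thus the stability and uniqueness of the power-law vortex are not open properties, even in the analytic topology on $g$.

\item A velocity that grows at infinity can be changed trivially by passing to an accelerated frame. The bound in (ii) excludes this: by Liouville's theorem, it determines $v_c$ from $\omega_c$.

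\item The profile is $g=g_\e$ for a small real $\e\ne0$, where $g_\e$ is the analytic curve through $g_0=\gamma$ defined in Section \ref{sec3}. We obtain unstable values of $\e$ accumulating at $0$. We do not prove that all small values are unstable.

\item The profile $g_\e$ has no rotational symmetry, and the proof uses this. So we do not decide the stability of the symmetric spirals in Theorem \ref{thm:SWZ}, nor the vanishing viscosity conjecture in \cite{SWZ}. Like those spirals, our solutions have infinite total energy. The number $200$ has not been optimized.
\end{enumerate}

We write $A\lesssim B$ for $A\le CB$ with $C$ depending only on $\mu$ and on fixed cutoff functions, $A\sim B$ if also $B\lesssim A$, and $\ip n=1+|n|$. A function has \emph{mode} $n$ if it is of the form $F(\beta)e^{in\phi}$; we then identify it with $F$.

\section{Sketch of the proof}

Let $\beta\approx t|x|^{-\al}$ be the angle through which a particle has turned. For large $\beta$, the spiral differs from the power-law vortex in two ways. Its vorticity carries filaments of relative size $\e$, and its streamlines have ellipticity of size $\e\beta^{-a}$, where
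\begin{equation}\label{a}
a=\sqrt{4\mu^2-2\mu+1}-(2\mu-1),\qquad \tfrac12<a<\tfrac12+\tfrac{3}{4(4\mu-1)}<0.501 .
\end{equation}
This is the exponent $\al_\mu$ of \cite{SWZ}. Elliptical corrections to spirals go back to Moore \cite{Mo}.

Consider a perturbation of frequency $\eta\gg1$ in $\log t$. Its angular mode $n$ resonates with the rotation at $\beta=\eta/n$. There it displaces the filaments, which excites the mode $n-1$. This mode is carried inward and resonates at $\beta=\eta/(n-1)$, with a gain of order $\e\eta/n^2$. This is the echo mechanism of \cite{BeM,DM,DZ}. By itself it only moves disturbances toward the center. But the ellipticity couples the resonance $n$ to the resonance $n+2$, which lies further out. The loop
\[
n\longrightarrow n+2\longrightarrow n+1\longrightarrow n
\]
has gain $\e^3\eta^{2-a}n^{a-4}$, which is large when $\eta$ is large.

The difficulty is that long chains of echoes amplify by a factor exponential in $\sqrt{\e\eta}$, so the loop cannot be isolated on the real axis. We deform $\beta$ into the complex plane, in the spirit of \cite{AC}. This damps the echoes and enlarges the ellipticity. In Section \ref{sec4} we construct the spiral on a suitable complex domain, for complex $\e$. In Section \ref{sec5} we reduce the linearized operator to the radial one, plus explicit rank-one echo terms, plus small errors.

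In Section \ref{sec6} we prove two facts about eigenvalues $\la$ with $|\Im\la|\sim R$.
\begin{itemize}
\item For all complex $|\e|<R^{-0.45}$, there is none with $\Re\la\sim R^{0.049}$.
\item For some complex $|\e|\ll R^{-0.499}$, there is one with $\Re\la$ equal to a large constant. This follows from the coefficient of $\e^3$ in the logarithm of a determinant, which is the sum of the loop gains.
\end{itemize}
If there were no unstable eigenvalue for real $\e$, the first fact and the cross theorem for separately holomorphic functions would contradict the second. Passing from complex to real parameters by several complex variables is familiar from the theory of resonances \cite{CH}.

In Section \ref{sec7} we construct the solutions $v_c$ as convergent series in $t^\Lambda$ and $t^{\bar\Lambda}$. There we use Elling's coordinates, in the form of a generating function, so that no derivative is lost. The appendices contain the ODE lemmas and the estimates near a resonance.

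\section{Lagrangian coordinates and reformulation}\label{sec3}

\subsection{The equations of the spiral}
Label the particles by $(\rho,\phi)\in\RR_+\times\TT$ and put
\[
\beta=t\rho^{-\al},\qquad y=\log\rho,\qquad \vartheta=\phi+\beta,\qquad D=\p_\beta .
\]
We look for a flow whose polar coordinates are
\begin{equation}\label{ansatz}
\log r=y+\xi(\beta,\phi),\qquad \theta=\vartheta+\zeta(\beta,\phi),\qquad u:=(\xi,\zeta).
\end{equation}
The case $u=0$ is the power-law vortex $\omega=\gamma r^{-\al}$. From now on $\nabla=(\p_y,\p_\vartheta)$ is the gradient in the variables $(y,\vartheta)$ at fixed $t$. On functions of $(\beta,\phi)$,
\begin{equation}\label{fields}
\p_\vartheta=\p_\phi,\qquad \p_y=\al\beta(\p_\phi-D),\qquad [D,\p_y]=\beta^{-1}\p_y .
\end{equation}

We prescribe the vorticity $\omega=\rho^{-\al}f(\phi)$ and the area form $dx=j(\phi)\rho\,d\rho\wedge d\phi$, where
\begin{equation}\label{f}
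f=f_0(\e)+2\e(\cos\phi+\cos2\phi),\qquad j=\frac{\al}{2-f}.
\end{equation}
The analytic function $f_0(\e)=\gamma+O(\e^2)$ is chosen so that $j$ has mean one. The labels are adapted to the core and are not the initial positions.

The velocity one-form is $\rho^\gamma(p\,d\log r+q\,d\theta)$, with $p=e^{2\xi}D\xi$ and $q=e^{2\xi}(1+D\zeta)$. Its differential must be $\omega\,dx$, and $jf=2j-\al$. So we have to solve
\begin{equation}\label{system}
\begin{cases}
e^{2\xi}\big[(1+\xi_y)(1+\zeta_\phi)-\xi_\phi\zeta_y\big]=j,\\
(\gamma p+p_y)\xi_\phi-p_\phi(1+\xi_y)+(\gamma q+q_y)(1+\zeta_\phi)-q_\phi\zeta_y=2j-\al .
\end{cases}
\end{equation}

Let $u$ be a real smooth solution with $\xi,\nabla u,Du$ uniformly small. Then \eqref{ansatz} is a diffeomorphism for each $t$. The flow preserves area and transports its vorticity, so it solves \eqref{vort} for $x\ne0$. The material curves $\phi=\text{const}$ are rays at $t=0$, and algebraic spirals $r\sim(t/\theta)^\mu$ near the center for $t>0$. The initial vorticity is \eqref{data} with
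\begin{equation}\label{g}
g_\e\big(\phi+\zeta(0,\phi)\big)=e^{\al\xi(0,\phi)}f(\phi).
\end{equation}

The origin is removable for every solution with $|v|\lesssim|x|^{1-\al}$ and $|\omega|\lesssim|x|^{-\al}$. Indeed, a cutoff at $|x|\sim r_0$ produces errors $O(r_0^{2-2\al})$ in the weak forms of $\operatorname{div}v=0$, $\operatorname{curl}v=\omega$ and $\omega_t+\operatorname{div}(\omega v)=0$. So such a field, if continuous up to $t=0$, is a weak solution.

\subsection{The linearized operator}
Let $\mathsf J=I+\nabla u$ be the Jacobian matrix of $(y,\vartheta)\mapsto(\log r,\theta)$, and let $A=(\det\mathsf J)\,\mathsf J^{-1}\mathsf J^{-T}$. Then $\Delta_xH\,dx=\nabla\cdot(A\nabla H)\,dy\wedge d\vartheta$. An infinitesimal displacement $\nabla_x^\perp\cS$ of the particles changes $\Psi$ by $H=\p_t\cS|_{\rho,\phi}$, and $\omega\,dx$ by $d\omega\wedge d\cS$. So the linearized equation is
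\begin{equation}\label{lin0}
\nabla\cdot(A\nabla H)\,dy\wedge d\vartheta=d\omega\wedge d\cS .
\end{equation}
Insert $\cS=t^\la\rho^\kappa Z(\beta,\phi)$ and $H=t^{\la-1}\rho^\kappa h(\beta,\phi)$. With $\nabla_\kappa=(\p_y+\kappa,\p_\phi)$ and $T=\beta D+\la$, we get $TZ=h$ and $\cL h=0$, where
\begin{equation}\label{L}
\begin{gathered}
\cL h=\nabla_\kappa\cdot(A\nabla_\kappa h)+\al f\beta Z_\phi-f_y\big(h-(\la+\mu\kappa)Z\big),\qquad f_y=\al\beta f',\\
Z=T^{-1}h:=\int_0^\beta\Big(\frac{\beta'}\beta\Big)^\la h(\beta',\phi)\frac{d\beta'}{\beta'} .
\end{gathered}
\end{equation}
We use $\kappa=\frac32$ to find eigenvalues, and $\kappa=\gamma$ for the nonlinear problem. In the latter case $\Lambda=\la-1$. We write $\Delta_\kappa=\nabla_\kappa\cdot\nabla_\kappa$.

On the mode $n$ we have $\Delta_\kappa=(\p_y+\kappa+|n|)(\p_y+\kappa-|n|)$. We invert the factors by
\begin{equation}\label{inverse}
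(\p_y+z)^{-1}F=\mu\int_\beta^{\beta_0}\Big(\frac\beta{\beta'}\Big)^{\mu z}e^{in(\beta-\beta')}F(\beta')\frac{d\beta'}{\beta'},
\end{equation}
with $\beta_0=\infty$ if $z>0$ and $\beta_0=0$ if $z<0$.

\section{The spiral in weighted holomorphic spaces}\label{sec4}

\subsection{Functional spaces}
Let $L\ge1$; the constants in this section do not depend on $L$. With $s=\Re\beta>0$, set
\[
\varpi=\frac{e^{2|\Im\beta|}}{(1+s)^{1/2}},\qquad \varpi_0=\frac{1+\varpi}{1+s},\qquad
\cD_L=\{|\Im\beta|<\log(1+s),\ \varpi<L\}.
\]
For $F=\sum F_n(\beta)e^{in\phi}$ with $F_n$ holomorphic in $\cD_L$, let
\[
\|F\|_w=\sum_ne^{|n|}\sup_{\cD_L}|F_n|/w .
\]
Sums of sup norms of Fourier coefficients are also used in \cite{Ch1}. Integrals $\int_\beta^\infty$ are estimated along the path that goes vertically to the real axis and then follows it, except for \eqref{inverse}.

For \eqref{inverse}, write $\cD_L=\{|\Im\beta|<b_L(s)\}$ and integrate along the curves $\Im\beta=\text{const}\cdot b_L(s)$. On them $|\Im\beta|$ increases and $|d\Im\beta|\le2\,d\log|\beta|$. Hence
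\begin{equation}\label{invbound}
\|(\p_y+z)^{-1}F\|_\varpi\lesssim|z|^{-1}\|F\|_\varpi
\end{equation}
if $|z|\ge\ip n/10$. The same holds if $|n|=2$ and $\mu z=-a$, because then $|e^{in(\beta-\beta')}|\le e^{2|\Im\beta|-2|\Im\beta'|}$ and $a>\frac12$.

The source terms will lie in the space $\cA$ with norm
\[
\|F\|_\cA=\|F\|_\varpi+\|\mathcal IF\|_{1+\varpi},\qquad \mathcal IF=(1+\beta)^2\int_\beta^\infty\frac{F\,d\beta'}{(1+\beta')^2}.
\]
The second term matters only for $|\beta|\ge1$. Direct integration, an integration by parts, and the identity $F_\phi=DF+\mu\beta^{-1}F_y$ give
\begin{equation}\label{A1}
\begin{gathered}
\|F\|_\cA\lesssim L\|F\|_{\varpi^2},\qquad \|F\|_\cA\lesssim\|F\|_{\varpi_0},\\
\|DF\|_\cA\lesssim\|(F,DF)\|_\varpi,\qquad \|F_\phi\|_\cA\lesssim\|(F,\nabla F)\|_\varpi .
\end{gathered}
\end{equation}
Since $F=-D\mathcal IF+2(1+\beta)^{-1}\mathcal IF$, for each fixed $l\ge1$ we also have
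\begin{equation}\label{A2}
\Big|\beta^l\int_\beta^\infty F\,\frac{d\beta'}{\beta'^l}\Big|\lesssim(1+\varpi)\|F\|_\cA,\qquad|\beta|\ge1 .
\end{equation}
The unknown lies in the space $\mathcal U$ of pairs $u=(\xi,\zeta)$ with $\zeta_0(0)=0$ and finite norm
\[
\|u\|_{\mathcal U}=\|(\xi,u_\phi,Du,\nabla Du)\|_\varpi+\|u_y\|_{1+\varpi}+\|\xi_0\|_{\varpi_0}.
\]

\subsection{Construction of the spiral}
The linear part of \eqref{system} is
\[
\mathcal Mu=\big(2\xi+\xi_y+\zeta_\phi,\ (\gamma+\p_y)(2\xi+D\zeta)+\gamma\zeta_\phi-D\xi_\phi\big).
\]

\begin{lem}\label{lemM}
The equation $\mathcal Mu=(F_1,F_2)$ has a unique solution in $\mathcal U$, and
\[
\|u\|_{\mathcal U}\lesssim\|(F_1,F_2)\|_*:=\|F_1\|_\cA+\|DF_1\|_\varpi+\|F_2\|_\cA .
\]
\end{lem}

\begin{proof}
We treat one mode $n$ at a time, with bounds uniform in $n$ and proportional to the data. Put $\xi^1=(\p_y+2+|n|)^{-1}F_1$. By \eqref{fields},
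\[
(\p_y+\gamma+|n|)D\xi^1=DF_1-i\al n\xi^1.
\]
So \eqref{invbound} shows that $\ip n\xi^1$, $\xi^1_y$, $\ip nD\xi^1$ and $\p_yD\xi^1$ are $O(\varpi)$.

If $n=0$, we must take $\xi=\xi^1$ and $D\zeta=(\p_y+\gamma)^{-1}F_2-2\xi$. By \eqref{A2}, both are $O(\varpi_0)$. Then $\zeta_y=-\al\beta D\zeta=O(1+\varpi)$, and $\p_yD\zeta=O(\varpi)$ by the equation.

Let $n\neq0$ and $u^1=(\xi^1,-i\operatorname{sgn}(n)\xi^1)$. The first component of $\mathcal Mu^1$ is $F_1$. The second is bounded in $\cA$ by \eqref{A1}, since $\xi^1_y=F_1-(2+|n|)\xi^1$ and $\p_yD\xi^1=D\xi^1_y-\beta^{-1}\xi^1_y$. Every solution of the first equation has the form $u=u^1+u^S$, where
\begin{equation}\label{uS}
u^S=(-inS,\,2S+S_y),\qquad \mathcal Mu^S=(0,\,\Delta_\gamma H+i\al\gamma nS),\qquad H=DS.
\end{equation}
So we must solve $\Delta_\gamma H+i\al\gamma nS=F$ with $F$ bounded in $\cA$. Lemma \ref{lemA2} gives uniqueness, and a solution with $n^2H,nH_y,H_{yy}=O(\varpi)$.

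Let $|\beta|\ge1$. By \eqref{A1}, $n^2H$ and $nH_y$ are bounded in $\cA$. Integrating $inH=DH+\mu\beta^{-1}H_y$, we find
\begin{equation}\label{Sy}
inS=H+\frac\mu\beta S_y,\qquad S_y=-\beta\int_\beta^\infty H_y\frac{d\beta'}{\beta'} .
\end{equation}
Insert $inH_y=DH_y+\mu\beta^{-1}H_{yy}$ and integrate by parts. This gives $nS_y=O(\varpi)$, and hence $n^2S=O(\varpi)$. It also shows that $nS$ is bounded in $\cA$, and so is $H_{yy}$ by the equation. By \eqref{fields},
\[
D(\beta^{-2}S_{yy})=\beta^{-2}(H_{yy}+\al\beta^{-1}S_y),\qquad S_{yy}=\al\beta(inS_y-H_y)-\al S_y .
\]
The second identity shows that $\beta^{-2}S_{yy}\to0$ at infinity. The first and \eqref{A2} then give $S_{yy}=O(1+\varpi)$.

For $|\beta|\le1$, integrating $n^2H$ bounds $n^2S$. Then $S_y=\al\beta(inS-H)$ bounds $nS_y$ and $S_{yy}$. Finally $Du^S=(-inH,\gamma H+H_y+i\al nS)$. So $u^S$ is bounded in $\mathcal U$.
\end{proof}

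\begin{prop}\label{spiral}
There is $\delta_0>0$ such that, for complex $\e$ with $L|\e|\le\delta_0$, the system \eqref{system} has a solution with $\|u\|_{\mathcal U}\lesssim|\e|$. It is holomorphic in $\e$, independent of $L$, and real for real $\e,\beta$. In particular,
\begin{equation}\label{Abound}
\|A-I\|_{1+\varpi}\lesssim|\e| .
\end{equation}
For $|\beta|\ge1$, the mode $2$ of $\p_\e A|_{\e=0}$ equals
\begin{equation}\label{tail}
c_te^{2i\beta}\beta^{-a}\mathbf A+O\big(1+|e^{2i\beta}\beta^{-a-1}|\big),\qquad
\mathbf A=\begin{pmatrix}iA_1&-A_2\\-A_2&-iA_1\end{pmatrix},
\end{equation}
where $c_t\ne0$, $A_1=4+4\al a$ and $A_2=4+\al a(2+\al a)$.
\end{prop}

\begin{proof}
Write \eqref{system} as $\mathcal Mu=(j-1,2j-2)+\mathcal Q(u)$. Each monomial of $\mathcal Q(u)$ contains at most one factor from $u_y$, and its other factors are $O(\varpi)$. A monomial with at least two such other factors is estimated by the first inequality in \eqref{A1}, using $\varpi<L$.

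The remaining monomials are $u_yw$, with $w$ a component of $\xi,u_\phi,Du$ or $Du_\phi$. In each case $w=Dw_1+O(\varpi_0)$ with $w_1=O(\varpi)$. For nonzero modes this follows from $\p_\phi=D+\mu\beta^{-1}\p_y$, and the zero mode of $w$ is $O(\varpi_0)$. Since $D(u_y)=O(\varpi)$,
\[
u_yw=D(u_yw_1)+O(\varpi^2)+O(L\varpi_0),
\]
and \eqref{A1} applies again. The $D$-derivative of the first component of $\mathcal Q$ involves only quantities in the norm of $\mathcal U$. Hence $\mathcal Q$ is analytic, and $\|\mathcal Q(u)\|_*\lesssim L\|u\|_{\mathcal U}^2$ for $L\|u\|_{\mathcal U}\le1$.

The pair $u^0=(\frac{\mu}{1+\beta}\p_\phi^{-1}(j-1),0)$ satisfies
\[
\|u^0\|_{\mathcal U}+\|\mathcal Mu^0-(j-1,2j-2)\|_*\lesssim|\e|.
\]
Lemma \ref{lemM} and the contraction principle for $u-u^0$ give the solution. Uniqueness in Lemma \ref{lemM} determines its Taylor coefficients in $\e$, which gives reality and independence of $L$.

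Let $\dot u$ be the mode $2$ of $\p_\e u|_{\e=0}$, so that $\mathcal M\dot u=(\mu,2\mu)$. By \eqref{uS}, $\dot u=(0,\frac\mu{2i})+u^S$, where $S\to0$ at $+\infty$, $DS$ is bounded near $0$, and $S-\frac{\mu}{2i\gamma}$ solves the homogeneous equation \eqref{hom}. In the notation of Lemma \ref{lemA1},
\[
S-\tfrac\mu{2i\gamma}=-\tfrac\mu{2i\gamma}S^f+c_tS^t .
\]
As $DS^f$ is unbounded near $0$, we have $c_t\ne0$.

The contribution of the terms other than $c_tS^t$ to $\nabla\dot u$ has an asymptotic expansion in powers of $\beta$. It is bounded on the real axis, hence $O(1)$. On $e^{2i\beta}\beta^{-a}$, the operator $\p_y$ acts as multiplication by $\al a$. Since $\p_\e A=(\operatorname{tr}\nabla\dot u)I-\nabla\dot u-\nabla\dot u^T$ in this mode, \eqref{tail} follows.
\end{proof}

\section{Analysis of the linearized problem}\label{sec5}

\subsection{Contours and functional spaces}
A \emph{contour} is a curve $\beta=s-ib(s)$, $s>0$, where $b=0$ or
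\begin{equation}\label{contour}
b(s)=\min\Big\{c\log(1+\delta_1s),\ \Big(c\log(1+\delta_1s_*)-\log\frac s{s_*}\Big)_+\Big\}.
\end{equation}
Here $0.48\le c\le0.5$ and $s_*\ge1/\delta_1$. The small constant $\delta_1\le10^{-2}$ is fixed in Lemma \ref{radial}. We have $|b'|\le\delta_1$, $|sb'|\le1$ and $b-sb'\ge0$. We take $\kappa=\frac32$, and when $b=0$ we also allow $\kappa=\gamma$. We always assume that the contour lies in some $\cD_L$ with $L|\e|\le\delta_0$, and we decrease $\delta_0$ when needed.

Let $\tau=\log s$ and $\fg=d\log\beta/d\tau=1+O(\delta_1)$. Lebesgue norms refer to $d\tau$, and $\ip{F,G}=\int FG\,d\beta/\beta$. Let $X$ be the Hilbert space with norm
\[
\|h\|_X^2=\sum_n\|\p_yh_n\|_2^2+\ip n^2\|h_n\|_2^2 .
\]
On the mode $n$, this norm is equivalent to $\|\p_\tau(e^{-ins}h)\|_2+\ip n\|h\|_2$, so $\|h\|_\infty\lesssim\ip n^{-1/2}\|h\|_X$. We identify operators $X\to X^*$ with bilinear forms, pairing the mode $n$ with the mode $-n$. By \eqref{inverse} and Schur's test, $\Delta_\kappa:X\to X^*$ has a uniformly bounded inverse $G$, and
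\begin{equation}\label{G}
\al\gamma\|G\|_{L^2\to L^2}\le\frac{\al\gamma}{4-\gamma^2}<\frac12 .
\end{equation}

Write $\la=\sigma-i\eta$ with $\sigma\ge10$ and $\eta\ge0$. When $b=0$, the case $\eta<0$ follows by conjugation. The kernel of $T^{-1}$ has modulus $\exp(-\int_{\tau'}^\tau d)$, where
\[
d=\Re(\la\fg)\ge\tfrac12\big(\sigma+\eta(b-sb')/s\big).
\]
We say that we are in the \emph{high frequency regime} if $|\la|$ is large and either
\[
b=0,\ \ \sigma\ge|\la|^{1/2},\qquad\text{or}\qquad b\ne0,\ \ \sigma\le\eta,\ \ |\la|^{0.9}\le s_*\le10|\la| .
\]
In this regime $b\lesssim\log|\la|$, and
\begin{equation}\label{H}
d\gtrsim\min\{|\la|^{1/2},|\la|/s\}\qquad\text{for }s\ge1 .
\end{equation}

We decompose \eqref{L} as
\[
\cL=\cL_0+E+\e W+B,\qquad \cL_0=\Delta_\kappa+W_0,\qquad W_0=\al\gamma\beta\p_\phi T^{-1}.
\]
Here $E=\nabla_\kappa\cdot(A-I)\nabla_\kappa$, $Bh=(f_0/\gamma-1)W_0h-f_yh$, and
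\begin{gather*}
W(h,k)=\sum_{n}\sum_{\ell=\pm1,\pm2}c_{n\ell}\,w(h_n,k_{-n-\ell}),\\
w(h,k)=\la\ip{T^{-1}h,\beta k},\qquad c_{n\ell}=i\al\ell+\frac{i(\al n+\kappa\ell)}\la .
\end{gather*}
An integration by parts shows that $h\mapsto f_yh$ has norm $O(|\e|)$.

\subsection{Non-resonant estimates}
In this subsection $h$ has mode $n$, $k$ has mode $-n'$, $\ell=n'-n$, $|\ell|\le2$ and $(n,n')\ne(0,0)$. Put $m_n=\la+in\beta$. Then $T=m_n-\mu\p_y$ on the mode $n$, and the transpose is $T^t=m_{n'}+\mu\p_y$ on the mode $-n'$. So, with $h^\flat=h/m_n$ and $k^\flat=\beta k/m_{n'}$,
\begin{gather}
T^{-1}h=h^\flat+\mu T^{-1}\p_yh^\flat,\qquad T^{-t}(\beta k)=k^\flat-\mu T^{-t}\p_yk^\flat,\label{ibp}\\
w(h,k)=\la\ip{h^\flat,\beta k}+\mu\la\ip{\p_yh^\flat,k^\flat}-\mu^2\la\ip{T^{-1}\p_yh^\flat,\p_yk^\flat}.\label{three}
\end{gather}
If $\ell\ne0$, then \eqref{fields} also gives
\begin{equation}\label{mismatch}
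\ip{h,\beta k}=\frac{i\mu}\ell\big(\ip{\p_yh,k}+\ip{h,\p_yk}\big).
\end{equation}

If $\eta\ge|\la|/2$ and $1\le n\le|\la|^{1/2}$, the mode $n$ resonates at $s_n=\eta/n$. We then put
\[
\beta_n=s_n-ib(s_n),\qquad \chi_n=\chi(\eta/s-n),\qquad \tilde\chi_n=\tilde\chi(\eta/s-n),\qquad J_n=\{|\eta/s-n|<\tfrac12\}.
\]
Here $\chi$ is a cutoff supported in $[-10^{-3},10^{-3}]$ and equal to $1$ near $0$, while $\tilde\chi$ is supported in $(-\frac12,\frac12)$ and equal to $1$ on $[-\frac13,\frac13]$. In all other cases $\chi_n=0$. We call $h$ \emph{non-resonant} if it vanishes where $\chi_n=1$, and $k$ non-resonant if it vanishes where $\chi_{n'}=1$.

The resonant parts are described by the next lemma, which is proved in Appendix \ref{appB}.

\begin{lem}\label{res}
In the high frequency regime, let $h,k$ have modes $n,-n$ and norm at most one, with $\chi_n\ne0$. Put
\[
P=\la T^{-1}(\chi_nh),\qquad P^*=\la T^{-t}(\chi_nk),\qquad K_n=1+\Big(\frac{s_n}{\sigma+n}\Big)^{1/2}.
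\]
\begin{enumerate}[(i)]
\item $\|P\|_\infty\lesssim s_n^{1/2}$ and $\|P\|_{L^2(J_n)}\lesssim K_n$. The same holds for $P^*$.
\item $|\ip{P,\chi_nk}|\lesssim1/n$. For fixed $n$, uniformly as $|\la|\to\infty$,
\[
\ip{P,\chi_nk}=\int\frac{\la\,\chi_n^2hk}{\la+ins}\,d\tau+o(1).
\]
\item If $\psi$ is supported in $J_n$, $|\psi|\le1$ and $|\p_\tau\psi|\le n$, then $|\ip{\psi P,P^*}|\lesssim K_n$.
\item For fixed $\sigma$, uniformly in $n\le|\la|^{1/3}$ as $\eta\to\infty$,
\begin{align*}
\ip{\chi_nh,(\beta/s_n)^\la}&=(2\pi/\eta)^{1/2}e^{i\eta+i\pi/4}e^{-in\beta_n}\big(h(\beta_n)+o(n^{-1/2})\big),\\
\ip{\chi_nk,(\beta/s_n)^{-\la}}&=(2\pi/\eta)^{1/2}e^{-i\eta-i\pi/4}e^{in\beta_n}\big(k(\beta_n)+o(n^{-1/2})\big).
\end{align*}
\end{enumerate}
\end{lem}

\begin{lem}\label{nonres}
In the high frequency regime, let $\|h\|_X,\|k\|_X\le1$.
\begin{enumerate}[(i)]
\item If $|n|\ge|\la|^{1/2}-2$, then $|w(h,k)|\lesssim|\la|/n^2$.
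\item If $|n|,|n'|\le|\la|^{1/2}$, $\ell\ne0$, and $h,k$ are non-resonant, then $|w(h,k)|\lesssim1$.
\item If $|n|\le|\la|^{1/2}$, $\ell=0$, and $h$ or $k$ is non-resonant, then
\[
W_0(h,k)=\al\gamma\ip{in\beta h/m_n,k}+O(|\la|^{-1/2}).
\]
The main term is $O(|n|\|h\|_2\|k\|_2)$.
\item The norm of $W_0$ on the mode $n$ is $O(1/\ip n)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\bar s=8\max\{1,|\la|/|n|\}$ and split $k$ by a cutoff varying on $[\bar s/2,\bar s]$. For $s\le\bar s$, \eqref{H} gives $d\gtrsim\max\{1,s\}$, so $T^{-t}\beta$ is bounded on $L^2$ there by Schur's test. For $s\ge\bar s/2$ we have $|m_{n'}|\gtrsim|n|s$ and we use \eqref{ibp}. Thus $\|T^{-t}(\beta k)\|_2\lesssim1/|n|$.

(ii) On the support of $h$ we have $|m_n|\gtrsim(|\la|+|n|s)/\ip n$. The factor $1/\ip n$ is needed only for $s\in[s_n/2,2s_n]$. The same holds for $k$. Hence $m_n\p_yh^\flat$ and $s^{-1}m_{n'}\p_yk^\flat$ are bounded in $L^2$.

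The first term in \eqref{three} is bounded by \eqref{mismatch}. The second is bounded because $|\la|s/|m_nm_{n'}|\lesssim\ip n$. For the third, note that for $s'\le s$ in the supports,
\[
\frac{|\la|s}{|m_{n'}(s)m_n(s')|}\lesssim\frac s{s'}+n\mathbf 1_{[s_n/2,2s_n]}(s').
\]
Since $d\ge5$ everywhere and $d\gtrsim n$ for $s\sim s_n$, Schur's test applies.

(iii) By symmetry, let $h$ be non-resonant. For $(1-\chi_n)k$, the last two terms in \eqref{three} are bounded as in (ii), and $W_0=i\al\gamma nw/\la$. For $\chi_nk$, the error given by \eqref{ibp} is at most
\[
Cn\|\p_yh^\flat\|_2\|T^{-t}(\beta\chi_nk)\|_2\lesssim n\cdot s_n^{-1}\cdot\frac{s_n}{|\la|}\Big(\frac{s_n}n\Big)^{1/2}\lesssim|\la|^{-1/2},
\]
by the sup bound in Lemma \ref{res} (i) and \eqref{H}.

(iv) This follows from (i), (iii) and Lemma \ref{res} (ii).
\end{proof}

\subsection{Independence of the contour}
The next lemma does not require the high frequency regime.

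\begin{lem}\label{fredholm}
$\cL:X\to X^*$ is Fredholm of index zero and holomorphic in $(\e,\la)$. For $\kappa=\frac32$, it is invertible on a contour if and only if it is invertible for $b=0$. For $b=0$, it is invertible for $(\kappa,\la)=(\gamma,\la)$ if and only if it is for $(\frac32,\la+\frac\mu2-1)$.
\end{lem}

\begin{proof}
Consider $\cL^z=\Delta_\kappa+z(\cL-\Delta_\kappa)$ for $|z|<1.1$. Let $\psi(s)\in[0,1]$ vanish for $s\le\bar s$ and equal $1$ for $s\ge2\bar s$, where $\bar s\gg|\la|$.

If $h$ or $k$ is multiplied by $1-\psi$, then $W_0(h,k)$ and $W(h,k)$ are bounded by $C_{\la,\bar s}\|h\|_X\|\min(s,1/s)k\|_2$. So these parts are compact. On the support of $\psi$ we have $|m_n|\gtrsim|\la|+|n|s$ for all $n$. There \eqref{three} and \eqref{mismatch} show, as above, that $W=O(1)$ and $W_0=\al\gamma\,in\beta/m_n+O(1/\bar s)$, with $|n\beta/m_n|\le1.1$. By \eqref{G} and \eqref{Abound}, $\cL^z$ is the sum of an invertible operator and a compact one. The bounds are locally uniform, which gives holomorphy.

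By the analytic Fredholm theorem, $\cL$ fails to be invertible exactly when some function $z\mapsto\ip{(\cL^z)^{-1}F,F'}$ has a pole at $z=1$. It suffices to take $F,F'$ of the form $\beta^l(1+\beta)^{-l-1}e^{in\phi}$, $l\ge1$. Their span is dense in $X^*$ on every contour, because polynomials in $\beta/(1+\beta)$ are dense in the continuous functions on an arc.

The Taylor coefficients of $A$ in $\e$ are trigonometric polynomials in $\phi$. So each Taylor coefficient of $\ip{(\cL^z)^{-1}F,F'}$ at $(z,\e)=(0,0)$ is a finite sum of iterated integrals of holomorphic functions, each of which is $O(|\beta|)$ at $0$. The contours coincide for large $s$. By Cauchy's theorem the coefficient does not depend on the contour. Hence neither does the meromorphic function.

For the last statement, conjugation by $\beta^{\mu/2-1}$ transforms one expression \eqref{L} into the other. It also preserves \eqref{inverse}, since $\kappa-|n|$ has the same sign for both values of $\kappa$. Now use the same argument with compactly supported $F,F'$.
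\end{proof}

\subsection{The radial operator}

\begin{lem}\label{radial}
If $\delta_1$ is small, then in the high frequency regime $\cL_0$ has a uniformly bounded inverse $\cG$. On the mode $n$, $\|\cG-G\|\lesssim1/\ip n$.
\end{lem}

\begin{proof}
For $n=0$ we have $W_0=0$. Let $n\ne0$, and in this proof let $y=-\mu\log(s/|\la|)\in\RR$. Consider the Rayleigh operator
\[
\mathcal R=\p_y^2-n^2+\al\gamma V,\qquad V=\frac{ine^{-\al y}}{\hat\la+ine^{-\al y}},\qquad|\hat\la|=1,\quad\Re\hat\la\ge0,\quad\Im\hat\la\le0 .
\]
For $\hat\la=-i$, $V$ means the limit from $\Re\hat\la>0$. If $n>0$, this is a real principal value plus a nonzero imaginary multiple of a Dirac mass at a point $y_c$. As a form on $H^1$, $V$ is continuous in $\hat\la$. Its norm on $X$ is $O(1/|n|)$.

We claim that $\mathcal R:e^{\kappa'y}H^1\to e^{\kappa'y}H^{-1}$ is invertible if $\kappa'=\gamma$ or $|\kappa'-\frac32|\le2\al|n|$. The form $V-\mathbf 1_{y<0}$ is compact and $\al\gamma<|n^2-\kappa'^2|$, so the index is zero. Let $\mathcal R\psi=0$, with $\psi$ in a sum of these spaces.

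If $|n|\ge2$, then $\psi$ decays exponentially at both ends, and
\[
\int|\psi'|^2+n^2|\psi|^2=\al\gamma\int V|\psi|^2.
\]
For $\Re\hat\la>0$, $\Im V$ has a fixed sign, so $\psi=0$. For $\hat\la=-i$ and $n<0$, we have $0<V<1$, so $\psi=0$. For $\hat\la=-i$ and $n>0$, the imaginary part gives $\psi(y_c)=0$. As $V<0$ for $y>y_c$, $\psi$ vanishes there.

If $|n|=1$, the solutions behave like $e^{\pm(1-\al)y}$ at $-\infty$. Since $\kappa'>1$, $\psi$ vanishes up to $y_c$, or everywhere if $V$ is regular.

Whenever $\psi$ vanishes on one side of $y_c$, Hardy's inequality gives $V\psi\in L^2_{\rm loc}$. So $\psi\in C^1$ and $\psi(y_c)=\psi'(y_c)=0$, and Gronwall's inequality gives $\psi=0$. This proves the claim, and shows that the inverses for different $\kappa'$ agree.

The inverses are bounded uniformly in $\hat\la$. Using the two extreme values $\kappa'=\frac32\pm2\al|n|$, we see that they decay exponentially between distant unit intervals. So they remain bounded with the weight $e^{\kappa y-nb}$, as $|\p_yb|\le\al$. For large $|n|$ the same follows from a Neumann series. The bound is thus independent of $n$ and $\delta_1$.

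Under $\psi=e^{\kappa y}e^{-in\beta}h$, the space $X$ becomes this weighted space, and $\Delta_\kappa$ becomes $\p_y^2-n^2+O(\delta_1)$. We fix $\delta_1$ so that this error can be absorbed. For each fixed $n$, Lemmas \ref{res} (ii) and \ref{nonres} (iii) give $W_0=\al\gamma V+o(1)$ with $\hat\la=\la/|\la|$. Large $|n|$, and the estimate of $\cG-G=-GW_0\cG$, are covered by Lemma \ref{nonres} (iv).
\end{proof}

\subsection{Reduction to the echo operator}
Call $(n,\ell)$ \emph{low} if $\ell\in\{\pm1,\pm2\}$ and $|n|,|n+\ell|\le|\la|^{1/2}$. The \emph{echo operator} is $\cE=\sum\cE_{n\ell}$, summed over low pairs, where
\[
\cE_{n\ell}(h,k)=c_{n\ell}\,w(\chi_nh_n,\chi_{n'}k_{-n'}),\qquad n'=n+\ell .
\]
The supports are disjoint and ordered. So $\cE_{n\ell}=0$ for $\ell>0$, while for $\ell<0$ it has rank one:
\begin{equation}\label{rankone}
\cE_{n\ell}(h,k)=c_{n\ell}\la\,\ip{\chi_nh_n,\beta^\la}\ip{\chi_{n'}\beta k_{-n'},\beta^{-\la}} .
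\end{equation}

We have $\int d\,d\tau=[\sigma\log|\beta|-\eta\arctan(b/s)]$. Thus, over an interval with $s\sim s_n$ on which $\eta/s$ stays within distance $2$ of $n$ and changes by $\Delta\ge\frac14$,
\[
\int d\,d\tau\ge\Delta\,b(s_n)+\frac{\sigma}{Cn}-C .
\]
Together with the sup bound in Lemma \ref{res} (i), this yields
\begin{gather}
\|\cE_{n\ell}\|\lesssim\frac{s_n}n\exp\Big(-(|\ell|-0.002)b(s_n)-\frac\sigma{Cn}\Big),\label{echo}\\
\big\|(1-\tilde\chi_n)(1+s/s_n)P\big\|_2+\big\|(1-\tilde\chi_n)P^*\big\|_2\lesssim\varrho_n:=s_n^{1/2}\exp\Big(-\frac{b(s_n)}4-\frac\sigma{Cn}\Big).\label{rho}
\end{gather}

The interactions in $W$ between a resonant and a non-resonant function are large. The next proposition removes them by two nilpotent correctors.

\begin{prop}\label{normal}
In the high frequency regime there are operators $\cC,\cC^*$ on $X$, independent of $\e$, with $\cC^2=(\cC^*)^2=0$, such that
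\[
\cL(h+\e\cC h,\,k+\e\cC^*k)=(\cL_0+\e\cE+\cN_1+\cN_2)(h,k).
\]
Here $\cN_1(h,k)=E(h+\e\cC h,k+\e\cC^*k)$ and
\begin{align*}
\|\cN_1\|&\lesssim|\e|L+|\e|^3\max_nK_n^2\big(1+\varpi(\beta_n)\big),\\
\|\cN_2\|&\lesssim|\e|\big(1+\max_n\varrho_n\big)\big(1+|\e|\max_nK_n\big)^2 .
\end{align*}
\end{prop}

\begin{proof}
All operators below, except $E$, shift modes by a bounded amount. So it suffices to estimate them on unit vectors with a single mode. We will use that $nK_n/s_n\lesssim1$.

By Lemma \ref{nonres}, the pairs that are not low contribute $O(1)$ to $W$. So do the parts with two non-resonant arguments. Let $(n,\ell)$ be low, let $k$ be non-resonant, and put $P=\la T^{-1}(\chi_nh)$. By \eqref{ibp},
\[
w(\chi_nh,k)=\la\ip{\chi_nh,k^\flat}-\mu\ip{P,\p_yk^\flat}.
\]
The first term is $O(1)$ by \eqref{mismatch}. In the second we insert $\tilde\chi_n$, at the cost $O(\varrho_n)$. On $J_n$ we have $|m_{n'}|\sim s_n$. The function $\psi=\tilde\chi_nk\,\p_y(\beta/m_{n'})$ satisfies $\|\psi\|_2\lesssim1$ and $\|\p_y\psi\|_2\lesssim n$. Applying \eqref{ibp} once more,
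\[
\ip{P,\psi}=\la\ip{\chi_nh,\psi/m_{n'}}-\mu\ip{P,\p_y(\psi/m_{n'})}=O(1+nK_n/s_n)=O(1).
\]
Therefore
\begin{equation}\label{U}
w(\chi_nh,k)=-\mu\Big\langle\tilde\chi_n\frac\beta{m_{n'}}P,\p_yk\Big\rangle+O(1+\varrho_n).
\end{equation}
In the same way, for non-resonant $h$ and $P^*=\la T^{-t}(\chi_{n'}\beta k/s_{n'})$,
\begin{equation}\label{V}
w(h,\chi_{n'}k)=\mu\Big\langle\p_yh,\tilde\chi_{n'}\frac{s_{n'}}{m_n}P^*\Big\rangle+O(1+\varrho_{n'}).
\end{equation}

We define the correctors by summing, over low pairs, the terms
\[
(\cC h)_{n'}=-\mu^2c_{n\ell}\,\tilde\chi_n\frac{\beta}{m_{n'}^2}P,\qquad
(\cC^*k)_{-n}=-\mu^2c_{n\ell}\,\tilde\chi_{n'}\frac{s_{n'}}{m_n^2}P^* .
\]
The first is supported in $J_n$, where $\chi_{n'}=0$. Hence $\cC^2=0$ and $\cE(\cC h,\cdot)=0$. Regarding $P$ as a function of mode $n'$, we have $\mu\p_yP=m_{n'}P-\la\chi_nh$. Thus
\begin{equation}\label{Cy}
n\|(\cC h)_{n'}\|_2\lesssim1,\qquad \p_y(\cC h)_{n'}=-\mu c_{n\ell}\tilde\chi_n\frac\beta{m_{n'}}P+O_{L^2}(1).
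\end{equation}
In particular, this piece of $\cC$ has norm $O(K_n)$. The same statements hold for $\cC^*$, with the opposite sign in \eqref{Cy}. By \eqref{U} and \eqref{V},
\[
W(h,k)=\cE(h,k)-\Delta_\kappa(\cC h,k)-\Delta_\kappa(h,\cC^*k)+O(1+\max\varrho_n)\|h\|_X\|k\|_X .
\]

Substitute $h+\e\cC h$ and $k+\e\cC^*k$ in the form
\[
\Delta_\kappa(h,k)-\e\Delta_\kappa(\cC h,k)-\e\Delta_\kappa(h,\cC^*k).
\]
By nilpotency the result is $\Delta_\kappa(h,k)-\e^2\Delta_\kappa(\cC h,\cC^*k)$. The intervals $J_n$ are disjoint, so only pieces from the same resonance meet in the last term. By \eqref{Cy} and Lemma \ref{res} (iii), it is $O(|\e|^2\max K_n)$.

The form $\cE$ is unchanged by the substitution. The forms $W_0(\cC\cdot,\cdot)$ and $W_0(\cdot,\cC^*\cdot)$ are bounded, by \eqref{Cy} and Lemma \ref{nonres} (iii). Since $B=O(|\e|)$, we obtain the bound for $\cN_2$. The bound for $\cN_1$ follows from \eqref{Abound}, because $E$ is local and $\varpi\sim\varpi(\beta_n)$ on $J_n$.
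\end{proof}

\section{Existence of an unstable eigenvalue}\label{sec6}

In the next two propositions $\kappa=\frac32$. By Lemma \ref{fredholm}, invertibility of $\cL(\e,\la)$ may be tested on any contour that lies in some $\cD_L$ with $L|\e|\le\delta_0$.

\begin{prop}\label{free}
Let $R$ be large and $\Sigma=R^{0.049}$. Then $\cL(\e,\sigma-i\eta)$ is invertible for all complex $|\e|<R^{-0.45}$, $\Sigma<\sigma<2\Sigma$ and $R<\eta<4R$.
\end{prop}

\begin{proof}
Take $c=0.48$ and $s_*=R^{0.952}$ in \eqref{contour}. On this contour
\[
\varpi\lesssim1+s_*^{0.46}\min\{1,(s_*/s)^2\}.
\]
So we may take $L\sim R^{0.438}$, and $L|\e|\lesssim R^{-0.012}$. Since $K_n^2\lesssim s_n/\Sigma$, we have
\[
\|\cN_1\|\lesssim R^{-0.012}+R^{-1.35}\Sigma^{-1}(R+s_*^{1.46})\lesssim R^{-0.009}.
\]
If $s_n\ge s_*$, then $\sigma/n\gtrsim R^{0.001}$. So $\varrho_n$ and $\|\cE_{n\ell}\|$ decay faster than any power of $R$. If $s_n\le s_*$, then $\varrho_n\lesssim R^{0.38}$, and \eqref{echo} gives
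\[
|\e|\|\cE_{n\ell}\|\lesssim R^{-1.45}s_*^{2-0.998c}\le R^{-0.002}.
\]
Finally $\|\cN_2\|\lesssim R^{-0.45+0.38+0.051}=R^{-0.019}$. The claim follows from Proposition \ref{normal} and Lemma \ref{radial}.
\end{proof}

\begin{prop}\label{zero}
Let $\sigma_0$ be sufficiently large and let $0<c_1<1$. For arbitrarily large values of $R$, there is a complex $\e$ with $|\e|<c_1R^{-0.499}$ such that $\cL(\e,\sigma_0-2iR)$ is not invertible.
\end{prop}

\begin{proof}
Let $\eta=2R$ and $\la=\sigma_0-i\eta$. We choose $\sigma_0$ first and then let $R\to\infty$. Take $c=0.498$ and $s_*=10R$, so that $L\sim R^{0.496}$. Suppose that $\cL$ is invertible on the disc $|\e|<\e_2:=c_1R^{-0.499}$. In Steps 1 and 2, constants may depend on $c_1$.

\textbf{Step 1. The determinant.} Let $\cE_n=\cE_{n,-1}$ and $\cE'=\sum_{2\le n\le R^{1/3}}\cE_n$. By \eqref{rankone} and Lemma \ref{res} (iv), for unit vectors $h,k$,
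\begin{equation}\label{En}
\cE_n(h,k)=-\frac{2\pi\al\eta}{n-1}\Big(\frac{n-1}n\Big)^\la e^{-in\beta_n+i(n-1)\beta_{n-1}}\Big(h(\beta_n)k(\beta_{n-1})+o(1/n)\Big).
\end{equation}
The exponential has modulus $\sim s_n^{-c}$. So, with a constant independent of $\sigma_0$ and $c_1$,
\begin{equation}\label{Ennorm}
\|\cE_n\|\lesssim R^{1-c}n^{c-2}\big(1-\tfrac1n\big)^{\sigma_0}.
\end{equation}
The numbers $\|\cE_n\|$ are the singular values of $\cE'$, whose trace norm is therefore $O(R^{0.502})$.

Put $\cN=\cN_1+\cN_2+\e(\cE-\cE')$. We have $K_n\lesssim R^{1/2}$ and $\varrho_n\lesssim R^{0.38}$, and $\|\cE-\cE'\|\lesssim R^{1/3}$ by \eqref{echo}. With a dot denoting $\p_\e$ at $\e=0$, Proposition \ref{normal} gives
\[
\|\cN\|\lesssim R^{-0.001}\quad\text{for }|\e|<\e_2,\qquad \dot\cN=\dot E+O(R^{0.38}).
\]
Let $\cG_\e=(\cL_0+\cN)^{-1}$. The holomorphic function $\mathsf D(\e)=\det(1+\e\cG_\e\cE')$ has no zeros in the disc, $\mathsf D(0)=1$, and
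\[
\log|\mathsf D|\le\sum_n\log\big(1+CR^{0.003}n^{-3/2}\big)\lesssim R^{0.002}.
\]
By the Borel--Carath\'eodory inequality, the coefficient $\mathsf d_3$ of $\e^3$ in $\log\mathsf D$ satisfies
\begin{equation}\label{upper}
|\mathsf d_3|\lesssim R^{0.002}\e_2^{-3}\lesssim R^{1.499}.
\end{equation}

\textbf{Step 2. The cubic coefficient.} Write $\cG_\e=\cG-\e\,\cG\dot\cN\cG+\e^2\cG''+\cdots$. Cauchy's estimate gives $\|\cG''\|\lesssim R^{-0.001}\e_2^{-2}\lesssim R^{0.997}$. Expanding the logarithm,
\[
\mathsf d_3=\operatorname{tr}(\cG''\cE')+\operatorname{tr}(\cG\dot\cN\cG\cE'\cG\cE')+\tfrac13\operatorname{tr}(\cG\cE')^3 .
\]
The last trace vanishes, because $\cG$ preserves modes and $\cE'$ lowers them. Hence
\begin{equation}\label{sum}
\mathsf d_3=\sum_{1\le n\le R^{1/3}-2}\mathsf t_n+O(R^{1.499}),\qquad \mathsf t_n=\operatorname{tr}(\cG\dot E\cG\cE_{n+1}\cG\cE_{n+2}).
\end{equation}

\textbf{Step 3. The loop gains.} Constants are now independent of $\sigma_0$ and $c_1$. Only the mode $2$ of $\dot A$ enters $\mathsf t_n$. By \eqref{tail} it is $O(R^{2c-a})$ on the contour. So \eqref{Ennorm} gives
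\begin{equation}\label{tn}
|\mathsf t_n|\lesssim R^{2-a}n^{-3}\Big(\frac n{n+2}\Big)^{\sigma_0}.
\end{equation}
Let $\mathsf t_n^0$ be $\mathsf t_n$ with each $\cG$ replaced by $G$. By Lemma \ref{radial}, $\mathsf t_n-\mathsf t^0_n$ obeys \eqref{tn} with an extra factor $1/n$.

Fix $n\ge2$. By \eqref{En}, we may replace the echo operators by point evaluations. We may also keep only the leading term of \eqref{tail}. Both errors in $\mathsf t_n^0$ are $o(R^{2-a})$. Put $y=-\mu\log\beta$ and $y_n=-\mu\log\beta_n$. After conjugation by $e^{in\beta}e^{-\kappa y}$, the kernel of $G$ is a fixed multiple of $n^{-1}e^{-n|y-y'|}$, where $|y-y'|$ means $\pm(y-y')$ according to the order on the contour. So the middle factor $G$ contributes a multiple of $1/(n+1)$, and $G\dot EG$ contributes a multiple of
\[
e^{\kappa(y_n-y_{n+2})}\int\beta^{-a}e^{-n|y-y_n|-(n+2)|y-y_{n+2}|}\;\mathbf A\binom{-\varsigma_n}{i}\cdot\binom{-\varsigma_{n+2}}{-i}\,dy .
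\]
Here $\varsigma_n$ is the sign of $\Re(y-y_n)$. The product involving $\mathbf A$ vanishes when $\varsigma_n=\varsigma_{n+2}$. Between $y_n$ and $y_{n+2}$ it equals $-2i(A_1+A_2)\neq0$. Substituting $q=\eta/\beta$, we find
\[
\mathsf t^0_n=\eta^{2-a}\Big(\frac n{n+2}\Big)^\la\big(\mathsf c\,\mathsf b_n+o(1)\big).
\]
The constant $\mathsf c$ depends only on $\mu$ and is nonzero because $c_t\ne0$, and
\[
\mathsf b_n=\frac1{n(n+1)^2}\Big(\frac n{n+2}\Big)^{\mu\kappa}\int_n^{n+2}\Big(\frac nq\Big)^{\mu n}\Big(\frac q{n+2}\Big)^{\mu(n+2)}q^{a-1}\,dq\sim n^{a-4}.
\]

By Dirichlet's approximation theorem, there are arbitrarily large $\eta$ with $|n^{i\eta}-1|<10^{-2}$ for all $n\le\sigma_0^2+2$. For such $\eta$,
\begin{align*}
\eta^{a-2}\Re\sum_n\frac{\mathsf t_n}{\mathsf c}&\ge\sum_{n\le\sigma_0^2}\big(C^{-1}n^{a-4}-Cn^{-4}\big)\Big(\frac n{n+2}\Big)^{\sigma_0}-C\sum_{n>\sigma_0^2}n^{-3}-o(1)\\
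&\ge C^{-1}\sigma_0^{a-3}-C\sigma_0^{-3}-o(1).
\end{align*}
For large $\sigma_0$ this has a positive limit. Since $2-a>1.499$ by \eqref{a}, this contradicts \eqref{upper} and \eqref{sum}.
\end{proof}

To pass to real $\e$ we use the cross theorem of Bernstein and Siciak; see \cite[Chapter 5]{JP}. Let $D_1,D_2\subset\mathbb C$ be bounded domains, and let each $S_i\subset D_i$ be an open interval or a nonempty open set. Let $\mathsf h_i$ be the upper semicontinuous regularization of the supremum of all subharmonic functions that are $\le1$ on $D_i$ and $\le0$ on $S_i$. The theorem says that a separately holomorphic function on $(S_1\times D_2)\cup(D_1\times S_2)$ extends holomorphically to $\{\mathsf h_1(z_1)+\mathsf h_2(z_2)<1\}$.

\begin{thm}\label{unstable}
Let $N\ge10$, $b=0$ and $\kappa=\gamma$. For arbitrarily large $R$, there are a real $\e$ and a complex $\Lambda$ with
\[
|\e|<R^{-0.45},\qquad \Re\Lambda\ge N,\qquad|\Lambda|\le5R,
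\]
such that $\cL(\e,\Lambda+1)$ has a nontrivial kernel in $X$.
\end{thm}

\begin{proof}
Fix $\sigma_0\ge N+\mu$ as in Proposition \ref{zero}. We work with $b=0$ and $\kappa=\frac32$. Let
\begin{gather*}
D_1=\{|\e|<R^{-0.45}\},\qquad S_1=D_1\cap\RR,\\
D_2=\{\sigma_0-1<\sigma<2\Sigma,\ R<\eta<4R\},\qquad S_2=D_2\cap\{\sigma>\Sigma\}.
\end{gather*}
By Lemma \ref{fredholm}, it suffices to show that $\cL$ is not invertible at some point of $S_1\times D_2$. Suppose otherwise. By Proposition \ref{free}, every matrix element of $\cL^{-1}$ is then separately holomorphic on the cross. So it extends to $\{\mathsf h_1+\mathsf h_2<1\}$.

For fixed $\e$, the inverse is meromorphic in $\la\in D_2$, with a pole at each point where $\cL$ is not invertible. By the maximum principle, each component of $\{\mathsf h_2<1-\mathsf h_1(\e)\}$ meets $S_2$. So the extensions agree with the meromorphic functions, and $\cL$ is invertible on $\{\mathsf h_1+\mathsf h_2<1\}$.

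Now $\mathsf h_1$ is the harmonic measure of the semicircle in each half disc, so $\mathsf h_1(\e)\le CR^{0.45}|\e|$. Also, $1-\mathsf h_2$ is the harmonic measure of the side $\sigma=\Sigma$ in a rectangle of height $3R\gg\Sigma$. So $1-\mathsf h_2(\sigma_0-2iR)\ge1/(2\Sigma)$. Hence $\cL(\e,\sigma_0-2iR)$ is invertible for all $|\e|<(2C)^{-1}R^{-0.499}$. This is false for the values of $R$ given by Proposition \ref{zero}.
\end{proof}

\section{Nonlinear problem and proof of the main theorem}\label{sec7}

Let $b=0$ and $\kappa=\gamma$. Fix a large $R$ and the real $\e$ given by Theorem \ref{unstable}. We call $\Lambda$ an eigenvalue if $\cL(\Lambda+1)$ is not invertible. There is an eigenvalue in the sector
\[
\Gamma=\{\Lambda:\ \Re\Lambda\ge N,\ |\Lambda|\le R\,\Re\Lambda\}.
\]

\subsection{The resolvent in the sector}
Let $\mathcal B$ be the Banach algebra of functions with continuous Fourier coefficients and $\sum_n\|F_n\|_\infty<\infty$. Then $\mathcal B_2=\mathcal B\cap L^2$ is an ideal. Set
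\[
X^\sharp=\{h:\ h,\nabla h\in\mathcal B_2\},\qquad Y^\sharp=\{F_0+\nabla\cdot F:\ F_0,F\in\mathcal B_2\}.
\]
For $\Lambda=\la-1\in\Gamma$, put $Z=T^{-1}h$ and $Q=h-(\la+\mu\gamma)Z=(\beta D+1-2\mu)Z$. By \eqref{fields},
\[
\beta Z_\phi=h-\la Z+\mu Z_y,\qquad (T-1)Z_y=h_y+\al(h-\la Z).
\]
The operators $\la T^{-1}$ and $\la(T-1)^{-1}$ have norm $O(R)$ on $L^2$ and on $L^\infty$. So, mode by mode and in either norm,
\begin{equation}\label{Q}
\|(Q,\nabla Q,\beta Z_\phi,\la Z,\la\nabla Z)\|\le C_R\|(h,\nabla h)\| .
\end{equation}

\begin{lem}\label{sector}
$\Gamma$ contains finitely many eigenvalues, and their eigenfunctions lie in $X^\sharp$. At the other points of $\Gamma$, $\cL(\Lambda+1)^{-1}:Y^\sharp\to X^\sharp$ is bounded, uniformly for large $|\Lambda|$.
\end{lem}

\begin{proof}
As $|\Lambda|\to\infty$ in $\Gamma$ we are in the high frequency regime, with $L=1$ and $K_n\lesssim R^{1/2}$. Since $\sigma/n\ge|\la|^{1/2}/R$, both $\max\varrho_n$ and $\|\cE\|$ tend to zero. So $\|\cN_1\|+\|\cN_2\|\lesssim R^{-0.35}$. By Proposition \ref{normal} and Lemma \ref{radial}, $\cL^{-1}:X^*\to X$ is uniformly bounded for large $|\Lambda|$. Finiteness follows from the analytic Fredholm theorem.

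By \eqref{L}, $\cL=\Delta_\gamma+E+\mathcal K$ with
\[
\mathcal Kh=\al f\beta Z_\phi+fQ_y-\p_y(fQ).
\]
Split $\mathcal K=\mathcal K^>+\mathcal K^<$ according to whether the mode of $h$ exceeds $n_1$ in modulus. By \eqref{Q}, $\mathcal K^>$ has norm at most $C_R/n_1$, both $X\to X^*$ and $X^\sharp\to Y^\sharp$. For large $n_1$, a Neumann series therefore inverts $\Delta_\gamma+E+\mathcal K^>$ in both settings.

On finitely many modes we have $X\subset\mathcal B_2$ and $L^2=(1+\p_y)X\subset Y^\sharp$. So $\mathcal K^<:X\to Y^\sharp$ is uniformly bounded. If $\cL h=F$, then $h=(\Delta_\gamma+E+\mathcal K^>)^{-1}(F-\mathcal K^<h)$, and the remaining claims follow.
\end{proof}

\subsection{The generating function}
Since $1+D\zeta>0$, we may use $(\theta,\phi,t)$ as coordinates, as in \cite{E1,E2,SWZ}. For the spiral, put $I=r^2/2$ and $I_0=j(\phi)\rho^2/2$. The form $dI\wedge d\theta-d\Psi\wedge dt$ restricts to the area form at fixed time and annihilates the particle direction. So it equals $dI_0\wedge d\phi$.

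Given a function $\cS(\theta,\phi,t)$, define
\[
I'=I-\cS_\theta,\qquad I_0'=I_0+\cS_\phi,\qquad \Psi'=\Psi+\cS_t,\qquad \omega'=f(\phi)\big(2I_0'/j(\phi)\big)^{-\al/2}.
\]
We regard $\Psi'$ and $\omega'$ as functions of the physical point with $r^2/2=I'$ and angle $\theta$. The one-form $I\,d\theta-I_0\,d\phi-\Psi\,dt$ has changed by $-d\cS$. Hence
\begin{equation}\label{closed}
\omega'\,(dI'\wedge d\theta-d\Psi'\wedge dt)=\omega'\,dI_0'\wedge d\phi .
\end{equation}
The right side is exact, as $\omega'$ is a function of $(I_0',\phi)$. Closedness of the left side is the equation $\omega'_t+\operatorname{div}(\omega'\nabla_x^\perp\Psi')=0$. So it only remains to solve $\Delta_x\Psi'=\omega'$.

Write $\cS=t\rho^\gamma Z(\beta,\phi,t)$, $h=(\beta D+t\p_t+1)Z$ and $Q=(\beta D+1-2\mu)Z$. The chain rule gives
\begin{equation}\label{increments}
\begin{gathered}
I'-I=-\frac{\rho^2Q}{1+D\zeta},\qquad \Psi'-\Psi=\rho^\gamma(h-Q),\\
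I_0'-I_0=\rho^2\Big(\beta Z_\phi-\frac{1+\zeta_\phi}{1+D\zeta}Q\Big).
\end{gathered}
\end{equation}
Let $\xi'=\xi+\frac12\log(I'/I)$, and let $\mathsf J',A'$ correspond to $(\xi',\zeta)$. The Poisson equation becomes
\begin{equation}\label{F}
\mathcal F:=\nabla_\gamma\cdot\big(A'\rho^{-\gamma}\nabla\Psi'\big)-e^{2\xi'}(\det\mathsf J')\,f\,(I_0'/I_0)^{-\al/2}=0 .
\end{equation}
By Proposition \ref{spiral} and \eqref{increments}, $\mathcal F=F_0+\nabla\cdot F$, where $F_0$ and $F$ are convergent power series in $(h,\nabla h,Q,\nabla Q,\beta Z_\phi)$ with coefficients in $\mathcal B$ and no constant term.

The form $\rho^\gamma\mathcal F\,dy\wedge d\vartheta$ is the pull-back of $(\Delta_x\Psi'-\omega')\,dx$, which vanishes for the spiral. So its linear part can be computed from the first variations at a fixed physical point. These are
\[
\delta\Psi=\cS_t+\Psi_I\cS_\theta=\rho^\gamma h,\qquad \delta\omega=\frac{\omega_\phi\cS_\theta-\omega_\theta\cS_\phi}{I_\phi}.
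\]
Here we used $\Psi_I=\dot\theta$ and $\p_\theta I_0=-I_\phi$. Thus $\delta\omega\,dx=d\omega\wedge d\cS$, and the linear part of \eqref{F} is \eqref{lin0}. On $h=t^\Lambda h_*(\beta,\phi)$ it equals $t^\Lambda\cL(\Lambda+1)h_*$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $v_0$ be the spiral and $g=g_\e$. For large $R$, Proposition \ref{spiral} and \eqref{g} give the bound on $g$, property (i), and property (ii) for $c=0$.

Choose an eigenvalue $\Lambda\in\Gamma$ of maximal real part and an eigenfunction $h_*\in X^\sharp$, real if $\Lambda$ is real. For $l+m\ge2$, the numbers $\Lambda_{lm}=l\Lambda+m\bar\Lambda$ lie in $\Gamma$ and have larger real part. By Lemma \ref{sector}, the operators $\cL(\Lambda_{lm}+1)^{-1}:Y^\sharp\to X^\sharp$ are uniformly bounded.

We look for
\[
h=\sum_{l+m\ge1}t^{\Lambda_{lm}}h_{lm}(\beta,\phi),\qquad h_{10}=\tfrac c2h_*,\quad h_{01}=\tfrac c2\bar h_*,\qquad \sum\|h_{lm}\|_{X^\sharp}<\infty,
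\]
with $Z_{lm}=(\beta D+\Lambda_{lm}+1)^{-1}h_{lm}$. Summable double sequences in $\mathcal B_2$ form a Banach algebra under convolution. So by \eqref{Q}, the nonlinear part $\mathcal F^{\ge2}$ of $\mathcal F$ is an analytic map $\ell^1(X^\sharp)\to\ell^1(Y^\sharp)$ near $0$. It vanishes to second order and has no components with $l+m\le1$. For small real $c$, the contraction principle solves
\[
h_{lm}=-\cL(\Lambda_{lm}+1)^{-1}\mathcal F^{\ge2}(h)_{lm},\qquad l+m\ge2,
\]
with $\sum_{l+m\ge2}\|h_{lm}\|_{X^\sharp}=O(c^2)$ and $h_{ml}=\bar h_{lm}$. This gives a real solution of \eqref{F} for $0<t\le1$.

By \eqref{Q} and \eqref{increments}, the quantities
\[
\xi'-\xi,\qquad \nabla(\xi'-\xi),\qquad \rho^{-\gamma}\nabla(\Psi'-\Psi),\qquad I_0'/I_0-1
\]
are continuous and $O(|c|t^{\Re\Lambda})$ uniformly in space. The function $I'$ is also $C^1$ in time, because $\sum\Lambda_{lm}Z_{lm}$ converges absolutely in $X^\sharp$. So $(\theta,\phi,t)\mapsto(I',\theta,t)$ induces a $C^1$ diffeomorphism onto $\{x\ne0,\ 0<t\le1\}$, and \eqref{closed} gives the transport equation in the sense of distributions.

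Put $\Psi_c=\Psi'$ and $v_c=\nabla_x^\perp\Psi_c$. The uniform bounds give (ii) for small $c$. They also show that $v_c$ and $\omega_c$ have the same limits at $t=0$ as $v_0$ and $\omega_0$. The origin is removable, as shown in Section \ref{sec3}, so $v_c$ is a weak solution.

Finally, the second derivatives of $\Psi_0$ in $(\log r,\theta)$ are $O(r^\gamma)$. So at the point $(I',\theta)$,
\[
\Psi_c-\Psi_0=\rho^\gamma h+O(t^{2\Re\Lambda}\rho^\gamma).
\]
As $\nabla h_*$ is bounded, this gives \eqref{expansion}, where $\psi$ is $\rho^\gamma h_*$ at $t=1$, written in the physical variables. The function $\Re(t^{i\Im\Lambda}\psi)$ does not tend to zero as $t\to0$. Hence different values of $c$ give different solutions.
\end{proof}

\appendix

\section{ODE lemmas for the spiral}

For $n\ne0$ let $\nu_n=(n^2-\al\gamma)^{1/2}$, so that $\mu(\nu_2-\gamma)=a$. On the mode $n$, consider
\begin{equation}\label{hom}
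\Delta_\gamma DS+i\al\gamma nS=0 .
\end{equation}
This is the generalized hypergeometric equation that appears in \cite{SWZ,Ch1}. The point $\beta=0$ is regular singular, with exponents $0$ and $\mu(2\pm|n|)$. If $|n|=1$, then $DS$ is bounded near $0$ for all solutions. If $|n|\ge2$, this holds on a subspace of codimension one. At infinity there is a fundamental system that behaves like $1$ and $e^{in\beta}\beta^{\mu(\gamma\pm\nu_n)}$.

\begin{lem}\label{lemA1}
For $|n|\ge2$, \eqref{hom} has solutions
\[
S^f=1+O(1/\beta),\qquad S^t=e^{in\beta}\beta^{\mu(\gamma-\nu_n)}\big(1+O(1/\beta)\big),
\]
with full asymptotic expansions as $\beta\to\infty$ in $\Re\beta>0$. Both $DS^f$ and $DS^t$ are unbounded near $0$.
\end{lem}

\begin{proof}
By conjugation we may assume $n\ge2$. Put $\mathsf n=\mu n$ and $\mathsf v=\mu\nu_n$, so that $0<\mathsf n-\mathsf v<1$. With $S=e^{in\beta}\beta^{2\mu}U$ and $\mathsf e=\beta D$, the equation becomes
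\[
(\mathsf e^2-\mathsf n^2)(\mathsf e+2\mu)U+(\mathsf e^2-\mathsf v^2)(in\beta U)=0 .
\]
Let $\Pi(z)=\Gamma(z-2\mu)\Gamma(z-\mathsf n)\Gamma(z+\mathsf n)/\Gamma(z+\mathsf v)$, where $\Gamma$ is Euler's function. The functional equation of $\Gamma$ shows that
\[
U^f=\int\frac{\Pi(z)}{\Gamma(z-\mathsf v)}(in\beta)^{-z}dz,\qquad U^t=\int\Pi(z)\Gamma(1+\mathsf v-z)(-in\beta)^{-z}dz
\]
are solutions. The path is a loop from $-\infty$ around the poles of $\Pi$, which crosses the real axis between $\mathsf n$ and $\mathsf v+1$.

These are the Meijer functions $G^{3,0}_{2,3}$ and $G^{3,1}_{2,3}$. Their asymptotic expansions begin with nonzero multiples of $e^{-in\beta}\beta^{-2\mu}$ and $\beta^{-\mathsf v-1}$, respectively; see \cite[Chapter V]{Lu}. In both integrals the pole $z=\mathsf n$ is not cancelled, and it is double if $n=2$. So near $0$ each $S$ is asymptotic to a nonzero multiple of $\beta^{\mu(2-n)}$, or of $\log\beta$ if $n=2$.
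\end{proof}

\begin{lem}\label{lemA2}
Let $n\ne0$, and let $F$ be holomorphic in $\cD_L$ with $|F|\le\varpi$. The equation $\Delta_\gamma DS+i\al\gamma nS=F$ has a unique solution such that $S\to0$ as $\beta\to+\infty$ and $H=DS$ is bounded near $0$. Uniformly in $n$ and $L$,
\[
n^2|H|+|nH_y|+|H_{yy}|\lesssim\varpi .
\]
\end{lem}

\begin{proof}
A homogeneous solution that tends to $0$ at infinity vanishes if $|n|=1$, and is a multiple of $S^t$ otherwise. So uniqueness follows from Lemma \ref{lemA1}.

Put $S=-\int_\beta^\infty H$. As in \eqref{Sy}, for $|\beta|\ge1$,
\[
inS=H-S_1,\qquad S_1=\mu\int_\beta^\infty H_y\frac{d\beta'}{\beta'}.
\]
Hence $n^2|H|+|nH_y|\le\varpi$ implies $|nS|\lesssim\varpi/|n|$ on all of $\cD_L$. For large $|n|$, the lemma follows from \eqref{invbound} and a Neumann series.

Now fix $n$. On $\cD_L\cap\{s>s_0\}$, write the equation as
\[
\big((\p_y+\gamma)^2-\nu_n^2\big)H=F+\al\gamma S_1,\qquad inS_1=\p_y\Big(\frac{\mu S_1}\beta\Big)-\frac{S_1+\mu H_y}\beta .
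\]
Invert the two first-order factors by \eqref{inverse}. If $|n|\ge2$, then for the factor with $z=\gamma-\nu_n<0$ take $\beta_0=s_0-i\operatorname{sgn}(n)b_L(s_0)$, and start along the vertical side. On that side $|e^{in(\beta-\beta')}|\varpi(\beta')\le\varpi(\beta)$. So \eqref{invbound} holds uniformly in $s_0$. The term $S_1$ then has relative size $O(1/s_0)$ in the norm $\|(H,H_y)\|_\varpi$. For large $s_0$ we obtain a solution with the required bounds for $s>s_0$. It continues to $\cD_L$.

Near $0$, a contraction on a small sector solves $\Delta_\gamma H+i\al\gamma n\int_0^\beta H=F$ with $H,H_y,H_{yy}$ bounded, since $\gamma\pm|n|\ne0$. The two solutions differ by a solution of \eqref{hom} with bounded coefficients. If $|n|=1$, we are done. If $|n|\ge2$, we add to the first solution the multiple of $S^t$ that makes $H$ bounded near $0$. This is possible by Lemma \ref{lemA1}. It preserves the bounds at infinity, because $|e^{in\beta}\beta^{\mu(\gamma-\nu_n)}|\lesssim\varpi$ for $|\beta|\ge1$ in $\cD_L$.
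\end{proof}

\section{Proof of Lemma \ref{res}}\label{appB}

Replace $h,k$ by $\chi_nh,\chi_nk$. Write $m=m_n=\sigma+nb+i(ns-\eta)$ and $\mathsf u=\log(s/s_n)$. On $J_n$,
\[
|\mathsf u|\lesssim1/n,\qquad |m|\gtrsim\eta|\mathsf u|,\qquad |\p_\tau m|\lesssim\eta,\qquad |\fg-1|\lesssim\frac{\log\eta}{s_n}.
\]
Also $\|h\|_\infty\lesssim n^{-1/2}$. The statements for $P^*$ follow by reversing the direction of $\tau$.

\textbf{Step 1. The sup bound and the bound in (ii).} Let $\mathfrak m=\bar m/(|m|^2+\eta)$. Then
\[
T^{-1}h=\mathfrak mh+T^{-1}\mathfrak r,\qquad \mathfrak r=\frac{\eta h}{|m|^2+\eta}+\mu\p_y(\mathfrak mh).
\]
Since $|\mathfrak m|\lesssim(\eta|\mathsf u|+\eta^{1/2})^{-1}$ and $|\p_\tau\mathfrak m|\lesssim(1+\eta\mathsf u^2)^{-1}$,
\[
\|\mathfrak r\|_1+\|T^{-1}h\|_\infty\lesssim\eta^{-1/2}\|h\|_\infty+\eta^{-3/4}\|h\|_X\lesssim(\eta n)^{-1/2}.
\]
This is the sup bound in (i). Next,
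\begin{equation}\label{B1}
\ip{T^{-1}h,k}=\ip{\mathfrak mh,k}+\ip{\mathfrak r,T^{-t}k},
\end{equation}
and the second term is $O(1/(\eta n))$. We have $|hk-(hk)(\beta_n)|\lesssim n^{-1/2}|\mathsf u|^{1/2}$, so this difference also contributes $O(1/(\eta n))$.

It remains to see that $\int_{J_n}\mathfrak m\,d\beta/\beta=O(1/\eta)$. Replacing $\fg$ by $1$, and $m$ by $\sigma+nb(s_n)+i\eta\mathsf u$, changes this integral by $O(1/\eta)$, since $m$ changes by $O(\eta\mathsf u^2+n|\mathsf u|)$. After the replacement, the real part of $\mathfrak m$ has integral at most $\pi/\eta$. The imaginary part is odd in $\mathsf u$, and the endpoints of $J_n$ are at comparable distances from $\mathsf u=0$.

\textbf{Step 2. The $L^2$ bound.} The function $Z=T^{-1}h$ solves $\p_\tau Z+\la\fg Z=\fg h$. Hence
\[
\int d\,|Z|^2d\tau=\Re\int Z\,\overline{\fg h}\,d\tau\lesssim\frac1{\eta n},
\]
by Step 1 with $k=\bar h$. The error from $\bar\fg-\fg$ is controlled by the sup bound. As $d\gtrsim\sigma+n$ on $J_n$, this completes (i).

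\textbf{Step 3. The limit in (ii).} Fix $n$, and put $\tilde h=e^{-ins}h$ and $\tilde k=e^{ins}k$. By \eqref{B1}, both forms in (ii) are bounded by $C\|\tilde h\|_{C^{1/4}}\|\tilde k\|_{C^{1/4}}+o(1)$. The embedding $H^1\subset C^{1/4}$ is compact. So it suffices to consider fixed smooth functions $\tilde h,\tilde k$ of $\mathsf u$, along a sequence with $\la/\eta\to\la_0$. Up to $o(1)$,
\begin{gather*}
\ip{P,k}=\frac\la\eta\int_0^\infty\!\!\int e^{-\Phi}\,\tilde h(\mathsf u-z/\eta)\,\tilde k(\mathsf u)\,d\mathsf u\,dz,\\
\Phi=\frac{\la z}\eta+i\eta e^{\mathsf u}(1-e^{-z/\eta})+\la\Big[\log\Big(1-\frac{ib}s\Big)\Big]_{\mathsf u-z/\eta}^{\mathsf u}.
\end{gather*}
Here $z\lesssim\eta$ and $\Re\Phi\ge0$. The $\mathsf u$-derivative of the middle term has size $z$. The last term is continuous and piecewise smooth in $\mathsf u$, and its derivative has size and total variation $O(1+z\eta^{-1}\log\eta)$. Two integrations by parts bound the inner integral by $C(1+z)^{-2}+C\eta^{-2}\log^2\eta$. For fixed $z$, $\Phi\to z(\la_0+ie^{\mathsf u})$. So the limit is
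\[
\la_0\int_0^\infty\!\!\int e^{-z(\la_0+ie^{\mathsf u})}\tilde h\tilde k\,d\mathsf u\,dz .
\]
This is also the limit of the right side in (ii).

\textbf{Step 4. Proof of (iii).} For $\mathsf u'\le\mathsf u\le0$ in $J_n$ we have $|m(\mathsf u')|\gtrsim|m(\mathsf u)|+\eta|\mathsf u-\mathsf u'|$. So \eqref{ibp} gives $|mT^{-1}h|\lesssim n^{-1/2}$ for $\mathsf u\le0$. With the symmetric statement for $k$,
\begin{equation}\label{B2}
\|mP\|_{L^2(\mathsf u\le0)}+\|mP^*\|_{L^2(\mathsf u\ge0)}\lesssim s_n .
\end{equation}

We now use a commutator identity of Mourre's type \cite{Mou}. By \eqref{fields}, $T\p_yP=\la\p_yh+i\al n\beta P$. Put $\psi_1=\psi/(i\al n\beta)$, so that $|\psi_1|\lesssim1/\eta$ and $|\p_y\psi_1|\lesssim1/s_n$. Then
\begin{align*}
\ip{\psi P,P^*}&=\ip{\p_yP,T^t(\psi_1P^*)}-\la\ip{\p_yh,\psi_1P^*}\\
&=-\la\ip{P,\p_y(\psi_1k)}+\ip{mP-\la h,(\p_y\psi_1)P^*}-\la\ip{\p_yh,\psi_1P^*}.
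\end{align*}
Each term is $O(K_n)$ by (i). For the term containing $mPP^*$, split the integral at $\mathsf u=0$ and use \eqref{B2}.

\textbf{Step 5. Proof of (iv).} The first integral equals $\int e^{i\eta(e^{\mathsf u}-\mathsf u)}\mathfrak a\,d\mathsf u$, where
\[
\mathfrak a=e^{\sigma\mathsf u}(1-ib/s)^\la\fg\,\tilde h .
\]
On the support,
\[
(1-ib/s)^\la=e^{-\eta b/s}(1+o(1)),\qquad |\eta b/s-nb(s_n)|\le10^{-3}b(s_n)+C.
\]
We may replace $\fg$ by $1$, with an error $O(\eta^{-0.99}e^{-nb(s_n)})$. Then $\|\mathfrak a\|_{H^1}\lesssim\eta^{0.001}e^{-nb(s_n)}$ for large $\eta$, and $\mathfrak a(0)=e^{-in\beta_n}h(\beta_n)(1+o(1))$.

Make the phase quadratic by a change of variable and apply Plancherel's formula. This gives
\[
\int e^{i\eta(e^{\mathsf u}-\mathsf u)}\mathfrak a\,d\mathsf u=(2\pi/\eta)^{1/2}e^{i\eta+i\pi/4}\big(\mathfrak a(0)+O(\eta^{-1/4}\|\mathfrak a\|_{H^1})\big).
\]
Since $\eta^{-0.249}=o(n^{-1/2})$ for $n\le|\la|^{1/3}$, the first formula in (iv) follows. The second is proved in the same way. \qed

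\end{document}
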